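\documentclass[a4paper]{article}
\usepackage{amsmath,amsthm,amssymb,fullpage}

\newcommand{\E}{\mathbb{E}}
\newcommand{\dP}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\1}{\mathbf{1}}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\card}{card}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}

\title{Limit laws for the empirical Kantorovich distance\\ in dimension three and higher}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the fluctuations of the $L_1$-Wasserstein distance between the uniform measure on the flat torus of dimension $d\ge3$ and the empirical measure of $n$ independent samples. In dimension three they have order $n^{-2/3}$ and the limit is a non-Gaussian series of chi-square variables. In dimension four the limit is Gaussian, with a logarithmic correction to the scale. Above dimension four an ordinary central limit theorem holds. The proof homogenizes an electrical network carried by the optimal partition.
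\end{abstract}

\section{Introduction}

This paper is about the fluctuations of optimal matching costs for random points. The first order behaviour of such costs has been studied since the theorem of Beardwood, Halton and Hammersley \cite{BHH} on the shortest tour. The cost considered here is the Kantorovich distance
$$W_1(\mu,\nu)=\inf_\pi\int|x-y|\,d\pi(x,y)=\sup_f\int f\,d(\nu-\mu),$$
where $\pi$ ranges over the couplings of $\mu$ and $\nu$, and $f$ over the $1$-Lipschitz functions.

The distance between the uniform law on the unit cube and the empirical measure of $n$ independent samples has order $n^{-1/d}$ when $d\ge3$ (Dudley \cite{Du}) and $\sqrt{\log n/n}$ when $d=2$ (Ajtai, Koml\'os and Tusn\'ady \cite{AKT}). After the works \cite{DY,BM}, Barthe and Bordenave \cite{BB} built a subadditive theory for optimization problems over two samples. In their last section they single out the distance from one sample to its own law for its role in statistics. The first order theory is now well developed. The normalized mean converges for $d\ge3$ \cite{DSS}, Huesmann and Wachtel \cite{HW} have shown that the constant does not depend on the boundary conditions, and the planar constants have been identified by Armegioiu, Goldman, Grotto and Trevisan \cite{AGGT}.

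Statistical use of the distance calls for its limit distribution, and here much less is known. On the line the answer is due to del Barrio, Gin\'e and Matr\'an \cite{BGM}. In general dimension there are central limit theorems for the cost of transporting a sample to a \emph{different} measure \cite{BL}, but their variance vanishes when the target is the law of the sample. For the quadratic cost and the uniform measure on the torus, the fluctuations were recently determined by Feng and Mordant \cite{FM} for $2\le d\le4$ and by Feng \cite{F} for $d\ge5$. That cost is special: its optimality equation linearizes to the Poisson equation with an explicit coefficient \cite{CLPS,AST}.

For $W_1$ there is no such linearization. The optimal $f$ solves an eikonal equation, and its gradient has modulus one however large $n$ is. The bounded difference inequality gives a variance $O(1/n)$; see \cite{DMT} for concentration results for related costs. To our knowledge, not even the order of the variance is available in the literature for $d\ge3$.

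Let $\lambda$ be the uniform measure on $\T=\R^d/\Z^d$, let $(Z_i)_{i\ge1}$ be independent with law $\lambda$, and set
$$W_n=W_1\Big(\frac1n\sum_{i=1}^n\delta_{Z_i},\,\lambda\Big).$$
We write $N$ and $N_k$, $k\in\Z^3$, for independent standard Gaussian variables.

\begin{theorem}\label{th:main}
There are constants $a_d,\tau_d\in(0,\infty)$ such that, in distribution and with convergence of the variances,
\begin{align*}
n^{2/3}\,(W_n-\E W_n)&\longrightarrow\frac1{8\pi^2a_3}\sum_{k\in\Z^3\setminus\{0\}}\frac{N_k^2-1}{|k|^2}&&\text{if }d=3,\\
\frac{n^{3/4}}{\sqrt{\log n}}\,(W_n-\E W_n)&\longrightarrow\frac{N}{8\pi a_4}&&\text{if }d=4,\\
n^{\frac12+\frac1d}\,(W_n-\E W_n)&\longrightarrow\tau_dN&&\text{if }d\ge5.
\end{align*}
\end{theorem}

Dimensions three and four are the main cases. There the fluctuations come from distances much larger than the spacing of the points, while the constant $a_d$ is determined at the scale of that spacing. It is the effective conductivity of a network attached to the optimal allocation of Lebesgue measure to a Poisson process (Proposition~\ref{prop:a}).

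The optimal transport divides the torus into $n$ cells, one for each point. The proof also gives the following description of the optimizers.

\begin{theorem}\label{th:second}
Let $d\ge3$. There are $C,c>0$, depending only on $d$, such that the cell containing a given point has diameter larger than $tn^{-1/d}$ with probability at most $C\exp(-t^c)$. If $d=3$ and $f_n$ is the optimal $1$-Lipschitz function with mean zero, then $n^{1/6}f_n$ converges in distribution in $L^2(\T)$ to $a_3^{-1}\Delta^{-1}\xi$, where $\xi$ is white noise with its mean removed.
\end{theorem}

Let us describe the method. When mass is added at one point, the derivative of the optimal function is the Green function of a network on the cells. We show that this network satisfies a Sobolev inequality for \emph{every} position of the points. Upper bounds on its conductances require the cells to be small. This does not follow from the usual monotonicity argument, since the cost is not strictly convex, and we prove it by comparing the optimal function with its translates, one scale after another. The Green function can then be homogenized. Two applications of the Efron--Stein inequality finally replace $W_n$ by a degenerate $U$-statistic.

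Several ideas are borrowed. Computing fluctuations by homogenizing a Hessian goes back to Naddaf and Spencer \cite{NS}; see also \cite{AFK}. The derivative of cell volumes is classical in semi-discrete transport \cite{GKL}. Our truncation estimates follow Stampacchia and Boccardo--Gallou\"et \cite{BG}. Section~\ref{sec:osc} combines Nirenberg's difference quotients with a good-$\lambda$ inequality, in the spirit of the large-scale regularity theory of \cite{AS}. Optimal stationary allocations were constructed, and shown to be unique, by Huesmann and Sturm \cite{HS}. The Hilbert space argument for $a_d$ is the usual one for random conductances \cite{Bi}. For $d\ge5$ we use stabilization of the add-one cost, as in Penrose and Yukich \cite{PY}. The inequalities of Efron--Stein, McDiarmid and Dudley can be found in \cite{BLM}.

Section~\ref{sec:det} introduces the network and proves the deterministic estimates. Section~\ref{sec:osc} bounds the cells of a uniform sample. Section~\ref{sec:stat} identifies the local limit and defines $a_d$. Section~\ref{sec:green} homogenizes the Green function, and Section~\ref{sec:laws} deduces the limit laws. Section~\ref{sec:final} discusses what remains open.

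\section{A deterministic setting}\label{sec:det}

Throughout, $d\ge3$, $n\ge2$ and $L=n^{1/d}$. We work on $\T_L=\R^d/L\Z^d$, which has volume $n$, and identify objects on $\T_L$ with periodic objects on $\R^d$. Norms, volumes of level sets and unrestricted sums over $i$ refer to one period. We write $B(x,R)$ for a ball and $B_R=B(0,R)$. Unless stated otherwise, $C$ and $c$ are positive constants depending only on $d$. We set
$$q=\frac d{d-2},\qquad \sigma_n^2=L\ \text{ if }d=3,\qquad\sigma_n^2=\log L\ \text{ if }d=4,\qquad\sigma_n^2=1\ \text{ if }d\ge5.$$

\subsection{Cells and conductances}

Let $\mu=\sum_im_i\delta_{x_i}$ have finitely many distinct atoms on $\T_L$, called sites. Put $\theta=\mu(\T_L)/n$ and
$$F(\mu)=W_1(\mu,\theta\,dx)=\max\Big\{\theta\int f\,dx-\int f\,d\mu:\ f\text{ is $1$-Lipschitz}\Big\}.$$
Let $u$ be a maximizer and $u_i=u(x_i)$. In an optimal plan, the distance from almost every $x$ to its destination $x_i$ equals $u(x)-u_i$. Hence
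\begin{equation}\label{eq:min}
u(x)=\min_i\{u_i+|x-x_i|\},
\end{equation}
where $i$ runs over all the sites in $\R^d$, and the plan determines $\nabla u$ almost everywhere. So $u$ is unique under the condition $\int u=0$. We call it the \emph{potential} of $\mu$.

The \emph{cell} $\Omega_i$ is the set where $i$ attains the minimum in \eqref{eq:min}. It is compact and star-shaped about $x_i$. If $u_j=u_i+|x_i-x_j|$ for some $i\ne j$, then $\Omega_j$ lies in a half-line. As the cells have positive volume, this shows that
\begin{equation}\label{eq:strict}
|u_i-u_j|<|x_i-x_j|,\qquad i\ne j.
\end{equation}
Write $r_i=|x-x_i|$ and $e_i=(x-x_i)/r_i$. On $\Gamma_{ij}=\Omega_i\cap\Omega_j$ we have $r_i-r_j=u_j-u_i$, and therefore
\begin{equation}\label{eq:angle}
r_ir_j|e_i-e_j|^2=|x_i-x_j|^2-(u_i-u_j)^2>0.
\end{equation}
Thus $\Gamma_{ij}$ lies in a smooth hypersurface with normal $e_i-e_j$. In particular $|\Omega_i|=m_i/\theta$. We let $T(x)=x_i$ on $\Omega_i$ and define, using surface measure,
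$$c_{ij}=\int_{\Gamma_{ij}}\frac1{|e_i-e_j|},\qquad b_{ij}=\int_{\Gamma_{ij}}|e_i-e_j|\qquad(i\neq j).$$
Three distinct unit vectors are never aligned, so the hypersurfaces cross transversally wherever three cells meet. It follows that, as long as \eqref{eq:strict} holds, the volumes and the $c_{ij}$ depend continuously on the sites and on the numbers $u_i$. Moreover, increasing $u_j$ moves $\Gamma_{ij}$ with normal speed $1/|e_i-e_j|$. So the volumes are $C^1$ functions of $(u_i)$, with
\begin{equation}\label{eq:deriv}
d|\Omega_i|=\sum_jc_{ij}(du_j-du_i).
\end{equation}

Two sites are \emph{neighbours} if $c_{ij}>0$. A \emph{cell function} is a function $f$ equal to a constant $f_i$ on each $\Omega_i$. Its distributional gradient $Df$ has mass $|\Gamma_{ij}||f_i-f_j|$ on $\Gamma_{ij}$. Since $Df=0$ only for constants, the graph of neighbours is connected. We put
$$g_i(f)^2=\sum_jc_{ij}(f_i-f_j)^2,\qquad\cE(f)=\frac12\sum_ig_i(f)^2,\qquad\Lambda_i=\sum_jc_{ij}|x_i-x_j|^2,$$
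and write $\cE(\cdot,\cdot)$ for the associated bilinear form.

\begin{lemma}\label{lem:geom}
For every cell function $f$,
\begin{equation}\label{eq:BV}
\Big(\sum_j|\Gamma_{ij}||f_i-f_j|\Big)^2\le C|\Omega_i|^{1-\frac1d}g_i(f)^2.
\end{equation}
If $f$ vanishes on at least half of $\T_L$, then
\begin{equation}\label{eq:sob}
\|f\|_{d/(d-1)}^2\le C\,\cE(f)\sum_{i:f_i\ne0}|\Omega_i|^{1-\frac1d}.
\end{equation}
Finally, let $s\le1\le\ell$. If $\Omega_i$ and its neighbours have volume at least $s$ and diameter at most $\ell$, then $\Lambda_i\le C\ell^5/s$.
\end{lemma}

\begin{proof}
On $\Gamma_{ij}$ the component of $e_i$ along the outer normal of $\Omega_i$ is $|e_i-e_j|/2$. By the divergence theorem and comparison with a ball of the same volume,
\begin{equation}\label{eq:b}
\sum_jb_{ij}=2(d-1)\int_{\Omega_i}\frac{dx}{|x-x_i|}\le C|\Omega_i|^{1-\frac1d}.
\end{equation}
Since $|\Gamma_{ij}|^2\le b_{ij}c_{ij}$, the Cauchy--Schwarz inequality gives \eqref{eq:BV}. If $f$ vanishes on half of the torus, the isoperimetric inequality gives $\|f\|_{d/(d-1)}\le C|Df|(\T_L)$. Every face carrying part of $Df$ bounds a cell where $f\neq 0$, so \eqref{eq:sob} follows from \eqref{eq:BV} and Cauchy--Schwarz.

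For the last claim take two neighbours, labelled so that $u_j-u_i=|x_i-x_j|\cos\vartheta$ with $0<\vartheta\le\pi/2$. On $\Omega_j$ we have $u_j-u_i\le r_i-r_j\le(x_j-x_i)\cdot e_i$. So $\Omega_j$ lies in a cone with apex $x_i$ and half-angle $\vartheta$, and $s\le C\ell^d\vartheta^{d-1}$. By \eqref{eq:angle}, $|e_i-e_j|\ge|x_i-x_j|\sin\vartheta/\ell$ on $\Gamma_{ij}$. Hence
$$c_{ij}|x_i-x_j|^2\le b_{ij}\,\ell^2/\sin^2\vartheta\le Cb_{ij}\,\ell^5/s,$$
and we conclude by \eqref{eq:b}.
\end{proof}

\subsection{Consequences of isoperimetry}\label{sec:add}

Fix distinct nonzero sites $x_1,\dots,x_{n-1}$ and let $x_0=0$. For $s\in[0,1]$ let $u^s$ be the potential of
$$\mu^s=s\delta_0+\sum_{i=1}^{n-1}\delta_{x_i},\qquad\theta_s=\frac{n-1+s}n\in[\tfrac12,1].$$
By uniqueness and compactness, $s\mapsto u^s$ is continuous. Numbers $u_i$ which produce the right cell volumes are optimal, by duality. So \eqref{eq:deriv}, connectedness and the inverse function theorem show that the $u^s_i$ are $C^1$ for $s>0$.

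Define the cell function $w=w^s=-\theta_s\,\partial_su^s$. It has mean zero. Differentiating $|\Omega_i|=m_i/\theta_s$ gives
\begin{equation}\label{eq:green}
\sum_jc_{ij}(w_i-w_j)=\1_{i=0}-\frac{|\Omega_i|}n,\qquad\text{that is,}\qquad\cE(w,f)=f_0-\frac1n\int f
\end{equation}
for every cell function $f$.

\begin{lemma}\label{lem:green}
We have $|\{|w|>t\}|\le Ct^{-q}$ for $0<t\le1$. Moreover $|w_i|\le C$ for $i\ne0$, and $|w_0|\le Cs^{\frac1d-1}$.
\end{lemma}

\begin{proof}
Let $M$ be a median of $w$. Fix a sign and set
$$V(t)=|\{\pm(w-M)>t\}|,\qquad f=\min\big((\pm(w-M)-t)_+,t\big).$$
By \eqref{eq:green}, $\cE(f)\le|\cE(w,f)|\le t$. All cells but $\Omega_0$ have volume at least one, so \eqref{eq:sob} gives
\begin{equation}\label{eq:level}
tV(2t)^{2-\frac2d}\le C\big(V(t)+V(t)^{1-\frac1d}\big).
\end{equation}
Let $S=\sup_{t\le1}t^qV(t)$, which is finite. As $q(2-2/d)-1=q$, we get $S^{2-2/d}\le C(1+S)$, and thus $S\le C$.

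Now \eqref{eq:level} shows that $V(t)<1$ for $t\ge C$. For such $t$ the level set is empty or equal to $\Omega_0$, and $V(2t)>0$ forces $t\le C|\Omega_0|^{1/d-1}$. This proves the three bounds for $w-M$. Integrating them gives $|M|\le n^{-1}\|w-M\|_1\le Cn^{-1/q}$, so they also hold for $w$.
\end{proof}

We record the consequences that will be used. For $d\ge5$ we fix an exponent $q_1\in(q,2)$. Then
\begin{equation}\label{eq:cons}
\|u^s-u^{s'}\|_\infty\le C|s-s'|^{\frac1d},\qquad\|w^s\|_2\le Cs^{-\frac12}\sigma_n,\qquad\|u^s-u^0\|_{q_1}\le C\ \text{ if }d\ge5.
\end{equation}
For fixed $s>0$, the bound $Ct^{-q}$ holds for all $t>0$, with $C$ depending on $s$. It bounds both the volume of $\{|w|>t\}$ and the number of cells in this set.

\section{Uniform torus samples}\label{sec:osc}

Let $X_i=LZ_i$, and let $u$ be the potential of $\sum_{i\le n}\delta_{X_i}$. It is a stationary random function. Set $\alpha=1/(20d^2)$. The aim of this section is the following estimate.

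\begin{proposition}\label{prop:osc}
For all $n$, all $x$ and all $R\ge1$,
$$\dP\big(\osc_{B(x,R)}u>CR^{1-\alpha}\big)\le C\exp(-cR^{\alpha/2}).$$
\end{proposition}

\subsection{A boundary functional}

Let $Q=[0,\rho]^d$ with $\rho\ge2$. For a finite set $\cY\subset Q$ and a $1$-Lipschitz function $h$ on $\partial Q$, let
$$H(h,\cY)=\max\Big\{\int_Qf-\sum_{y\in\cY}f(y):\ f\text{ is $1$-Lipschitz on }Q,\ f=h\text{ on }\partial Q\Big\}.$$

\begin{lemma}\label{lem:H}
Let $h,h'$ be $1$-Lipschitz on $\partial Q$ and $\delta=\|h-h'\|_\infty$.
\begin{itemize}
\item[(i)] If $\Psi:\R\to\R$ is non-decreasing and $1$-Lipschitz, and $\varphi=\Psi(h'-h)$, then
$$H(h+\varphi,\cY)+H(h'-\varphi,\cY)\ge H(h,\cY)+H(h',\cY).$$
\item[(ii)] The difference $H(h,\cY)-H(h',\cY)$ is at most $(\rho^d+\card\cY)\delta$ in absolute value. It changes by at most $\delta$ when a point is added to $\cY$.
\item[(iii)] If $\card\cY\le\rho^d$, then
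$$2H\Big(\frac{h+h'}2,\cY\Big)\ge H(h,\cY)+H(h',\cY)+c\rho^d\Big(\frac{\osc_{\partial Q}(h-h')}\rho\Big)^{6d}.$$
\end{itemize}
\end{lemma}

\begin{proof}
The map $(z,z')\mapsto z+\Psi(z'-z)$ is non-decreasing in each variable and commutes with adding a constant to both. So if $f$ and $f'$ are $1$-Lipschitz, then so is $f+\Psi(f'-f)$, and likewise $f'-\Psi(f'-f)$. Applying this to optimal $f,f'$ proves (i).

For (ii), let $\Psi$ be the truncation at $\pm\delta$. The operation then exchanges the boundary values of $f$ and $f'$, and moves each function by at most $\delta$. This gives the first bound. If $f$ is optimal for $(h,\cY\cup\{y\})$ and $f'$ for $(h',\cY)$, it also gives
$$H(h',\cY\cup\{y\})+H(h,\cY)\ge H(h,\cY\cup\{y\})+H(h',\cY)-\delta.$$
Exchanging $h$ and $h'$ completes (ii).

For (iii), let $f,f'$ be optimal, $\bar f=(f+f')/2$ and $\omega=\osc(h-h')$. The $2$-Lipschitz function $f-f'$ differs from its mean by at least $\omega/4$ on a set of volume $c\omega^d$. The Sobolev--Poincar\'e inequality gives $\int_Q|\nabla(f-f')|\ge c\omega^d$. By the parallelogram identity, $\phi:=1-|\nabla\bar f|\ge|\nabla(f-f')|^2/8$. Hence
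$$\int_Q\phi\ge\eta\rho^d,\qquad\eta=c(\omega/\rho)^{2d}.$$
Let $A$ be the union of $\cY$ and a non-empty finite subset of $\partial Q$, and let
$$f_A(x)=\min_{y\in A}\{\bar f(y)+|x-y|\}.$$
Up to a null set, $Q$ is partitioned into segments issued from the points of $A$, along which $f_A$ has slope one. Let $D(x)$ be the distance from $x$ to the far end of its segment. Along almost every segment, $f_A-\bar f$ starts from $0$ and grows at rate at least $\phi$. Integration in polar coordinates gives $\int_Q(f_A-\bar f)\ge\int_Q\phi D$.

On a segment of length $\ell$, the set $\{D<\varepsilon\}$ carries a fraction at most $\min(1,d\varepsilon/\ell)\le(d\varepsilon/\ell)^{1/2}$ of the polar volume. Therefore
$$|\{D<\varepsilon\}|\le C\sqrt\varepsilon\int_Q\mathrm{dist}(x,\cY\cup\partial Q)^{-1/2}dx\le C\sqrt\varepsilon\rho^d.$$
With $\varepsilon=c\eta^2$ we obtain $\int_Q(f_A-\bar f)\ge c\eta^3\rho^d$. As $A\cap\partial Q$ increases to a dense set, $f_A$ decreases to a $1$-Lipschitz function which equals $\bar f$ on $\cY\cup\partial Q$. This competitor proves (iii).
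\end{proof}

Let $\cY_0$ consist of $\lfloor\rho^d\rfloor$ independent uniform points of $Q$, and set $\bar H(h)=\E H(h-h(0),\cY_0)$. This functional is invariant under adding constants. It differs from $\E H(h,\cY_0)$ by a linear functional, so it satisfies (i) and (iii). We call $\cY$ \emph{good} if, for a suitable $C$,
$$|\card\cY-\rho^d|\le\rho^{d-1-\frac1d}\qquad\text{and}\qquad\sup_h|H(h-h(0),\cY)-\bar H(h)|\le C\rho^{d-\frac1d}.$$

\begin{lemma}\label{lem:good}
If $\rho\le L$, the set $\{X_1,\dots,X_n\}\cap Q$ is good with probability at least $1-C\exp(-c\rho^{1/3})$.
\end{lemma}

\begin{proof}
For $h(0)=0$ put $\Xi(h)=H(h,\cY_0)-\bar H(h)$. By Lemma~\ref{lem:H}(ii) and McDiarmid's inequality, $\Xi(h)-\Xi(h')$ is sub-Gaussian at the scale $C\rho^{d/2}\|h-h'\|_\infty$. It is also bounded by $C\rho^d\|h-h'\|_\infty$. Since $\partial Q$ has dimension $d-1$, the admissible $h$ have a $\delta$-net of cardinality $\exp(C(\rho/\delta)^{d-1})$, by the Kolmogorov--Tikhomirov bound. Dudley's chaining, stopped at $\delta_0=\rho^{-1/(d-1)}$, yields
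$$\E\sup_h|\Xi(h)|\le C\rho^d\delta_0+C\rho^{\frac d2}\int_{\delta_0}^{C\rho}(\rho/\delta)^{\frac{d-1}2}d\delta\le C\rho^{d-\frac1{d-1}}\log\rho\le C\rho^{d-\frac1d}.$$
Adding or removing a point changes every $H(h,\cdot)$ with $h(0)=0$ by at most $C\rho$. So $\sup|\Xi|$ exceeds its mean by $\rho^{d-1/d}$ with probability at most $\exp(-c\rho^{d-2-2/d})$. By Bernstein's inequality, the condition on the number of points fails with a probability of the same form. When it holds, the sample in $Q$ can be coupled with $\cY_0$ so that they differ by at most $\rho^{d-1-1/d}+1$ points. It remains to note that $d-2-2/d\ge1/3$.
\end{proof}

\subsection{Comparison with a translate}

\begin{proof}[Proof of Proposition~\ref{prop:osc}]
Call the numbers $2^{-k}L$, $k\ge0$, dyadic. Let $e$ be a coordinate vector and
$$p_r(t)=\dP\big(u(re)-u(0)>t\big).$$
Take a dyadic $r\le L/2$, larger than a suitable constant, and a dyadic $\rho\in(\frac12r^{1-2\alpha},r^{1-2\alpha}]$. Set $b=2\sqrt d\,\rho$. We claim that for $t\ge0$,
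\begin{equation}\label{eq:goodlambda}
p_r(t+3b)\le p_{2r}(2t)+\tfrac12p_r(t)+C\exp(-c\rho^{1/3}).
\end{equation}

The function $\tilde u=u(\cdot+re)$ is the potential of the translated sample. Put
$$v=\tilde u-u,\qquad\varphi=\tfrac12(v-t-b)_+.$$
Then $0\le\varphi\le r$, and both $u+\varphi$ and $\tilde u-\varphi$ are $1$-Lipschitz. Tile $\T_L$ by translates of $Q$. Lipschitz extensions in the different tiles can be glued together. So $u$ maximizes the sum over the tiles of the functionals $H$, and the same holds for $\tilde u$ with its own sample. Let $\cY,\tilde\cY$ be the traces of the two samples on $Q$. By stationarity,
$$\E\Theta\le0,\qquad\Theta=H(u+\varphi,\cY)-H(u,\cY)+H(\tilde u-\varphi,\tilde\cY)-H(\tilde u,\tilde\cY).$$

The oscillation of $v$ on $Q$ is at most $b$, so $\Theta=0$ unless $v(0)>t$. If $\cY$ and $\tilde\cY$ are good, we may replace $H$ by $\bar H$ in $\Theta$, at the price of an error $Cr\rho^{d-1-1/d}$. The resulting expression is non-negative by Lemma~\ref{lem:H}(i). If moreover $v(0)>t+2b$, then on $Q$ both $u+\varphi$ and $\tilde u-\varphi$ equal $(u+\tilde u)/2$ up to constants, and Lemma~\ref{lem:H}(iii) applies. When one of the samples is not good, we use Lemma~\ref{lem:H}(ii), Lemma~\ref{lem:good} and Cauchy--Schwarz. Altogether,
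\begin{equation}\label{eq:cacc}
\E\Big[\1_{v(0)>t+2b}\Big(\frac{|v(\rho e)-v(0)|}\rho\Big)^{6d}\Big]\le C\frac r\rho\,\rho^{-\frac1d}p_r(t)+C\exp(-c\rho^{1/3}).
\end{equation}

Suppose now that $v(0)>t+3b$ and that $u(2re)-u(0)=v(0)+v(re)\le2t$. Then $v(re)<t$. Going from $0$ to $re$ in $r/\rho$ steps of length $\rho$, there is a step which starts with $v>t+2b$ and along which $v$ drops by at least $b\rho/r$. By stationarity and Markov's inequality, this has probability at most $(r/\rho)^{6d+1}$ times the right-hand side of \eqref{eq:cacc}. Our choice of $\alpha$ makes $(r/\rho)^{6d+2}\rho^{-1/d}$ tend to zero as $r\to\infty$. This proves \eqref{eq:goodlambda}.

Iterating \eqref{eq:goodlambda} $\lceil r^\alpha\rceil$ times gives
$$p_r(t+C_1r^{1-\alpha})\le2p_{2r}(2t)+C\exp(-cr^\alpha).$$
Choose $A$ with $A(1-2^{-\alpha})\ge C_1$ and let $\pi_r=p_r(Ar^{1-\alpha})$. Then $\pi_r\le2\pi_{2r}+C\exp(-cr^\alpha)$, and $\pi_L=0$ by periodicity. Hence $\pi_r\le C\exp(-cr^\alpha)$. By reflection, the same bound holds for $u(0)-u(re)$.

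Finally, apply this to all edges in $B(x,CR)$ of the grids $r\Z^d$, for dyadic $r\in[\sqrt R,R]$. There are polynomially many such edges. Modulo periods, two points of $B(x,R)$ are joined by a path made of a bounded number of edges of each grid and of two segments of length $C\sqrt R$. Summing the increments along this path proves the proposition.
\end{proof}

From now on we use the notation of Section~\ref{sec:add} with $x_i=X_i$ for $1\le i\le n-1$.

\begin{corollary}\label{cor:radius}
For each $x$ there is a random variable $\cR_x\ge1$, with $\dP(\cR_x>R)\le C\exp(-cR^{\alpha/2})$, such that for all $R\ge\cR_x$ and $s\in[0,1]$:
\begin{itemize}
\item $\osc_{B(x,R)}u^s\le CR^{1-\alpha}$, and $B(x,R)$ contains at most $CR^d$ sites;
\item every cell of $u^s$ which meets $B(x,R)$ has diameter at most $CR^{1-\alpha}\le R/10$;
\item if $s>0$, then $\Lambda_i\le CR^5/s$ for each of these cells.
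\end{itemize}
\end{corollary}

\begin{proof}
By \eqref{eq:cons}, used at the origin and at $X_n$, we have $\|u^s-u\|_\infty\le C$. The first item follows from Proposition~\ref{prop:osc}, Chernoff's bound and a union bound over $R=2^k$. If $\Omega_i$ meets $B(x,R)$ and $D=\max_{\Omega_i}|\cdot-x_i|$, then $u^s$ oscillates by at least $D$ on $B(x,R+2D)$. So $D\le C(R+2D)^{1-\alpha}$. This gives the second item, once $\cR_x$ is taken larger than a suitable constant. The third follows from Lemma~\ref{lem:geom}.
\end{proof}

The same argument applied to $u$ proves the first assertion of Theorem~\ref{th:second}.

\section{The stationary allocation}\label{sec:stat}

\subsection{Local limits}

A \emph{stationary allocation} is a pair $(\cX,u)$, with translation invariant law, having the following properties. The set $\cX$ is a Poisson process of unit intensity on $\R^d$. The function $u$ is defined up to a constant and satisfies \eqref{eq:min} with sites $\cX$. Its cells have volume one, $u(x)=o(|x|)$ at infinity, and $\E|T(0)|<\infty$. As in Corollary~\ref{cor:radius}, the cells meeting $B_R$ then have diameter $o(R)$.

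\begin{lemma}\label{lem:local}
There is a stationary allocation. Its law is unique, and $u$ is a function of $\cX$. In particular it is ergodic and rotation invariant.

Let $s\in[0,1]$, let $R\to\infty$ with $R=O(L)$, and let $Y$ be uniform on $B_R$ and independent of the sample. Seen from $Y$, the sites, potential, cells and conductances of $\mu^s$ converge locally in distribution to those of the stationary allocation. The limit satisfies the bounds of Corollary~\ref{cor:radius}.
\end{lemma}

\begin{proof}
The sites seen from $Y$ converge to a Poisson process, and the potentials are $1$-Lipschitz. Pass to a subsequence along which these objects and $\cR_Y$ converge, almost surely in a Skorokhod representation. The limit is stationary because $R\to\infty$. By Corollary~\ref{cor:radius}, only boundedly many sites matter near a given compact set, so \eqref{eq:min} passes to the limit. Each limiting cell contains the upper limit of the approximating cells, so it has volume at least one. Hence \eqref{eq:strict} holds in the limit, and volumes and conductances converge. The limit is thus a stationary allocation.

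It remains to prove uniqueness. Couple two stationary allocations $u,u'$ so that they have the same $\cX$ and are conditionally independent given $\cX$. Let $T,T'$ be the corresponding maps and $v=u'-u$. Then
\begin{equation}\label{eq:mono}
v(Tx)-v(T'x)=\big[u'(Tx)+|x-Tx|-u'(x)\big]+\big[u(T'x)+|x-T'x|-u(x)\big]\ge0,
\end{equation}
and for almost every $x$ the inequality is strict when $Tx\ne T'x$. Let $\zeta\ge0$ be a smooth function supported in $B_1$, positive near the origin, and let $\zeta_K=\zeta(\cdot/K)$. Both $T$ and $T'$ send Lebesgue measure to the counting measure of $\cX$. Therefore
$$\int\zeta_K(Tx)\big(v(Tx)-v(T'x)\big)dx=\int v(T'x)\big(\zeta_K(T'x)-\zeta_K(Tx)\big)dx.$$
The right-hand side is at most $o(1)\int_{B_{2K}}|T-T'|=o(K^d)$. By the ergodic theorem, the non-negative stationary field \eqref{eq:mono} vanishes. So $T=T'$ and $\nabla u=\nabla u'$ almost everywhere. Taking $u,u'$ with the same law shows that $u$ is a function of $\cX$.
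\end{proof}

\subsection{Effective conductivity}

The \emph{current} of a cell function $\psi$ is the vector measure
$$J\psi=\frac12\sum_i\delta_{x_i}\sum_jc_{ij}(\psi_j-\psi_i)(x_j-x_i).$$
We say that $\psi$ is \emph{harmonic} if $\sum_jc_{ij}(\psi_j-\psi_i)=0$ for all $i$. For a stationary random measure, $\langle\cdot\rangle$ denotes its limiting mass per unit volume, as given by the ergodic theorem. Set $\bar\cE(\psi)=\langle\frac12\sum_ig_i(\psi)^2\delta_{x_i}\rangle$.

\begin{proposition}\label{prop:a}
There is $a=a_d\in(0,\infty)$ with the following property. Let $\psi$ be a random harmonic cell function of the stationary allocation, defined up to a constant. Assume that $(\cX,\psi)$ is stationary and that $\bar\cE(\psi)<\infty$ almost surely. Then $\langle J\psi\rangle=a\langle D\psi\rangle$ almost surely.
\end{proposition}

\begin{proof}
In almost every ergodic component of $(\cX,\psi)$, the marginal $\cX$ is still Poisson. So we may assume that the pair is ergodic. We may next replace the increments of $\psi$ by their conditional expectations given $\cX$. This preserves harmonicity, finiteness of the energy, and both averages.

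Let $\cH$ be the space of cell functions modulo constants which are equivariant functions of $\cX$ and have $\bar\cE<\infty$. It is a Hilbert space for $\bar\cE$, because the graph is connected. By \eqref{eq:BV}, the slope $\chi\mapsto\langle D\chi\rangle\in\R^d$ is continuous on $\cH$. Let $\cH_0$ be its kernel and $\Pi$ the orthogonal projection onto $\cH_0^\perp$.

For $p\in\R^d$ the function $\psi^p=p\cdot T$ belongs to $\cH$, by the bound on $\Lambda_i$. It has slope $p$, since $T(x)-x$ is stationary and integrable. So $\Pi\psi^p\ne0$ for $p\ne0$. By rotation invariance there is $a\in(0,\infty)$ such that
\begin{equation}\label{eq:defa}
\bar\cE(\Pi\psi^p,\Pi\psi^{p'})=a\,p\cdot p'.
\end{equation}
It suffices to show that $\psi\perp\cH_0$. Indeed, this gives $\psi=\Pi\psi^p$ with $p=\langle D\psi\rangle$, and then $p'\cdot\langle J\psi\rangle=\bar\cE(\psi,\psi^{p'})=a\,p\cdot p'$ for all $p'$.

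Let $\chi\in\cH_0$, normalized to have mean zero on $B_{2K}$. By the ergodic theorem, the functions $\chi(K\cdot)/K$ are bounded in $BV(B_2)$ and their gradients tend weakly to zero. So they tend to zero in $L^1(B_2)$. The truncation $\chi^\varepsilon$ of $\chi$ at $\pm\varepsilon K$ thus differs from $\chi$ at only $o(K^d)$ sites of $B_{3K/2}$.

Test the harmonicity of $\psi$ against $\zeta_K(x_i)\chi_i^\varepsilon$, with $\zeta_K$ as above, and use the discrete product rule. The term where the difference falls on $\zeta_K$ is at most
$$C\varepsilon\sum_{x_i\in B_{2K}}g_i(\psi)\Lambda_i^{1/2}=O(\varepsilon K^d).$$
The other term equals $K^d(\bar\cE(\psi,\chi)\int\zeta+o(1))$. Here the truncation is harmless, because the marks $g_i(\psi)g_i(\chi)$ are stationary and integrable, so any $o(K^d)$ sites contribute $o(K^d)$. Letting $K\to\infty$ and then $\varepsilon\to0$ gives $\bar\cE(\psi,\chi)=0$.
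\end{proof}

\section{The response to one point}\label{sec:green}

Let $G$ be the mean-zero solution of $-\Delta G=\delta_0-1/n$ on $\T_L$. On the cube $[-L/2,L/2]^d$ it satisfies $|G|\le C|x|^{2-d}$ and $|\nabla G|\le C|x|^{1-d}$. If $d=3$, set $G^\circ=G$. If $d=4$, let $G^\circ$ be $G\1_{|x|\ge1}$ minus its mean, which is $O(1/n)$. In both cases $\|G^\circ\|_2\asymp\sigma_n$.

\begin{proposition}\label{prop:response}
If $d\in\{3,4\}$, then $\E\|u^1-u^0+G^\circ/a\|_2^2=o(\sigma_n^2)$.
\end{proposition}

Recall that $u^1-u^0=-\int_0^1w^s\,ds/\theta_s$. By Minkowski's inequality, \eqref{eq:cons} and dominated convergence, it is enough to prove that
\begin{equation}\label{eq:goal}
\E\|w^s-G^\circ/a\|_2^2=o(\sigma_n^2)
\end{equation}
for each fixed $s\in(0,1]$. In this section $w=w^s$, and constants may depend on $s$.

\subsection{A single scale}

Let $R\to\infty$ with $R=O(L)$, and let $Y$ be as in Lemma~\ref{lem:local}. Constants may depend on an upper bound for $R/L$. Put
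$$I_i=\sum_jc_{ij}|w_i-w_j||x_i-x_j|\le g_i(w)\Lambda_i^{1/2},\qquad I=\sum_iI_i\delta_{x_i},$$
so that $|Jw|\le I$.

\begin{lemma}\label{lem:ui}
For some $\gamma>1$, the variables $R^{d-1}(|Dw|+I)(B(Y,1))$ are bounded in $L^\gamma$.
\end{lemma}

\begin{proof}
Let $w^{(t)}$ be the truncation of $w$ at $\pm tR^{2-d}$. By \eqref{eq:green}, $\cE(w^{(t)})\le2tR^{2-d}$. By Lemma~\ref{lem:green}, $w^{(t)}$ differs from $w$ at no more than $Ct^{-q}R^d$ sites. The density of $Y$ modulo $L$ is at most $CR^{-d}$. So for $k\ge1$,
\begin{equation}\label{eq:trunc}
\dP\big(w^{(t)}\ne w\text{ at a site of }B(Y,k)\big)\le Ck^dt^{-q},\qquad\E\sum_{x_i\in B(Y,k)}R^{2d-2}g_i(w^{(t)})^2\le Ck^dt.
\end{equation}
Let $S^2$ be the sum of $R^{2d-2}g_i(w)^2$ over the cells meeting $B(Y,1)$. If $\cR_Y\le k$, the sites of these cells and of their neighbours lie in $B(Y,2k)$. Taking $t=\tau^{2/(q+1)}$,
$$\dP(S>\tau)\le\dP(\cR_Y>k)+Ck^d(t^{-q}+t\tau^{-2})\le C\exp(-ck^{\alpha/2})+Ck^d\tau^{-\frac d{d-1}}.$$
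Choosing for $k$ a small power of $\tau$, we see that $S$ has bounded moments of every order less than $d/(d-1)$. By \eqref{eq:BV} and Corollary~\ref{cor:radius}, the variable in the statement is at most $S$ times a fixed power of $C\cR_Y$. H\"older's inequality concludes.
\end{proof}

\begin{lemma}\label{lem:scale}
We have $R^{-2}\,\E\int_{B_R}|w-G/a|\to0$.
\end{lemma}

\begin{proof}
It suffices to prove this along a subsequence of any given subsequence.

\emph{The local limit of $w$.} By Lemma~\ref{lem:ui}, the functions $R^{d-1}w(Y+\cdot)$, modulo constants, are tight in $L^1_{\rm loc}$. Take a joint limit $\psi$ with the objects of Lemma~\ref{lem:local}. It is a cell function, and $(\cX,\psi)$ is stationary. The values on the cells converge, since the cells converge and have positive volume. The right-hand side of \eqref{eq:green} is $o(R^{1-d})$ away from the origin, so $\psi$ is harmonic. By Fatou's lemma, $|D\psi|$ and $|J\psi|$ have finite intensity.

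We check that $\bar\cE(\psi)<\infty$. Fix $k$ and $t$. The values of $w$ on the sites of $B(Y,k)$ and on their neighbours differ from $w(Y)$ by $O(R^{1-d})=o(R^{2-d})$ in probability. So the probability that one of them is affected by the truncation at $\pm tR^{2-d}$ is at most
$$\dP\big(|w(Y)|>tR^{2-d}/2\big)+o(1)\le Ct^{-q}+o(1).$$
With the second bound in \eqref{eq:trunc}, this gives
$$\dP\Big(k^{-d}\sum_{x_i\in B_k}g_i(\psi)^2>\tau^2\Big)\le C(t^{-q}+t\tau^{-2}),$$
uniformly in $k$. Hence $\bar\cE(\psi)$ is almost surely finite, and Proposition~\ref{prop:a} applies.

\emph{Current and gradient.} Let $\eta_k$ be a smooth mollifier at scale $k$. By uniform integrability,
$$R^{d-1}\,\E\big|(Jw-aDw)*\eta_k(Y)\big|\longrightarrow\E\big|(J\psi-aD\psi)*\eta_k(0)\big|,$$
and the limit tends to zero as $k\to\infty$ by the $L^1$ ergodic theorem. Lemma~\ref{lem:ui} also gives
\begin{equation}\label{eq:mass}
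\E(|Dw|+I)(B_R)\le CR.
\end{equation}
These facts hold with $R$ replaced by any fixed multiple of it. Let $\zeta\in C_c^\infty(\R^d)$. In the integral below, replacing $Jw-aDw$ by its convolution with $\eta_k$ causes an error $O(k/R)$ in mean. Letting $n\to\infty$ and then $k\to\infty$, we get
\begin{equation}\label{eq:flux}
\E\Big|\frac1R\int\nabla\zeta(x/R)\cdot d(Jw-aDw)\Big|\longrightarrow0.
\end{equation}

\emph{The limiting equation.} Multiply \eqref{eq:green} by $\zeta(x_i/R)$ and sum over all sites of $\R^d$. With probability tending to one, all the cells involved have diameter $O(R^{1-\alpha})$. By Taylor's formula and \eqref{eq:mass},
$$\frac1R\int\nabla\zeta(x/R)\cdot dJw=\sum_{z\in L\Z^d}\zeta(z/R)-\frac{R^d}n\int\zeta+o(1)$$
in probability. Apart from the $o(1)$, the right-hand side equals $R^{-1}\int\nabla\zeta(x/R)\cdot\nabla G\,dx$. In view of \eqref{eq:flux}, the functions
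$$h_n(y)=R^{d-2}(aw-G)(Ry)$$
satisfy $\int h_n\Delta\zeta\to0$ in probability. They are tight in $L^1_{\rm loc}$, by \eqref{eq:mass} and Lemma~\ref{lem:green}. So any limit $h$ is harmonic on $\R^d$.

If $L/R$ converges, then $h$ is periodic with mean zero. If $L/R\to\infty$, then Lemma~\ref{lem:green} gives $\int_{B_K}|h|\le CK^2$ for all $K$. In both cases $h=0$, because $d\ge3$. Since $\int_{B_1}|h_n|\le C$, the convergence also holds in mean.
\end{proof}

\subsection{Convergence in quadratic mean}

\begin{proof}[Proof of \eqref{eq:goal} for $d=3$]
The functions $L(w-G/a)(L\cdot)$ on the unit torus are uniformly bounded in weak $L^3$, by Lemma~\ref{lem:green}. By Lemma~\ref{lem:scale} with $R=\sqrt3L$, their $L^1$ norms tend to zero in mean. So do the squares of their $L^2$ norms, and this is \eqref{eq:goal}.
\end{proof}

\begin{proof}[Proof of \eqref{eq:goal} for $d=4$]
Let $V(t)=|\{|w-G^\circ/a|>t\}|$. We have $V(t)\le\min(n,Ct^{-2})$, and $V(t)=0$ for $t\ge C$. Since $\|w-G^\circ/a\|_2^2=2\int tV(t)dt$, it is enough to show that $t^2\E V(t)\to0$ whenever $t\to0$ and $tL^2\to\infty$.

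Set $R=t^{-1/2}$ and fix a large $K$. By Lemma~\ref{lem:scale}, the part of the level set in $B_{2KR}$ has mean volume $o(R^4)$. Outside this ball, $|G^\circ|/a\le t/2$. It remains to prove that, for either sign, the set $A=\{\pm w>t/2\}\setminus B_{2KR}$ satisfies
\begin{equation}\label{eq:far}
\lim_{K\to\infty}\limsup_nR^{-4}\E|A|=0.
\end{equation}
As $|A|\le CR^4$, we may work on the event $\cR_0\le R$. Consider the cell functions
$$f=\min\big((\pm w-t/4)_+,t/4\big),\qquad\zeta_i=\min\big(1,\mathrm{dist}(x_i,L\Z^4)/(KR)\big).$$
The support of $f$ consists of at most $CR^4=o(n)$ cells. Let $\mathcal S$ be the set of their sites in $B_{2KR}$. Every pair of neighbours with $\zeta_i\ne\zeta_j$ lies in that ball. Since $\zeta_0=0$, equation \eqref{eq:green} gives $|\cE(w,\zeta^2f)|\le CtR^4/n$. We also have $\pm(w_i-w_j)(f_i-f_j)\ge(f_i-f_j)^2$. The product rule therefore yields
$$\sum_{i,j}c_{ij}(f_i-f_j)^2(\zeta_i^2+\zeta_j^2)\le\frac{CtR^4}n+\frac{Ct}{KR}\sum_{i\in\mathcal S}I_i.$$
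A second use of the product rule gives
$$\cE(\zeta f)\le\frac{CtR^4}n+\frac{Ct}{KR}\sum_{i\in\mathcal S}I_i+\frac{Ct^2}{(KR)^2}\sum_{i\in\mathcal S}\Lambda_i.$$

Lemma~\ref{lem:ui} at scale $3KR=o(L)$ and Corollary~\ref{cor:radius} show that, for large $n$,
$$\E\sum_{x_i\in B_{2KR}}\big((KR)^3I_i\big)^\gamma+\E\sum_{x_i\in B_{2KR}}\Lambda_i^4\le C(KR)^4,$$
with $C$ independent of $K$. Since $\card\mathcal S\le CR^4$, H\"older's inequality gives
$$\E\big[\cE(\zeta f)\1_{\cR_0\le R}\big]\le Ct\big(o(1)+K^{-4(1-1/\gamma)}+K^{-1}\big).$$
Finally $\zeta f=t/4$ on $A$, so \eqref{eq:sob} gives $t^2|A|^{3/2}\le CR^4\cE(\zeta f)$. As $R^4/t=R^6$, this proves \eqref{eq:far}.
\end{proof}

\section{Limit laws}\label{sec:laws}

Let $F_n=F(\sum_{i\le n}\delta_{X_i})=n^{1+1/d}W_n$, and let $F_n'$ be the cost with $X_n$ removed. The corresponding potentials are $u$ and $u^0$. Seen from $X_n$, the pair $(u,u^0)$ has the law of $(u^1,u^0)$. We use the Efron--Stein inequality in the following form: if $S$ is a symmetric function of $X_1,\dots,X_n$ and $S'$ is any function of $X_1,\dots,X_{n-1}$, then $\Var S\le n\,\E(S-S')^2$.

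\subsection{Dimensions three and four}

Define
$$U(x)=-\frac1a\sum_{i\le n}G^\circ(x-X_i),\qquad Q_n=\frac1a\sum_{i<j\le n}G^\circ(X_i-X_j),$$
and let $U'$ and $Q_n'$ be the same sums without $X_n$. The field $u-U$ is stationary and has spatial mean zero, so it is centered at every point. Apply the Efron--Stein inequality at each $x$ and integrate. By Proposition~\ref{prop:response},
\begin{equation}\label{eq:pot}
\E\|u-U\|_2^2\le n\,\E\|u^1-u^0+G^\circ/a\|_2^2=o(n\sigma_n^2).
\end{equation}
It follows that $\E\|u^0-U'\|_2^2=o(n\sigma_n^2)$ as well.

The cost $F(\mu)$ is the maximum of $-\int f\,d\mu$ over $1$-Lipschitz functions with mean zero. Hence
$$-u^0(X_n)\le F_n-F_n'\le-u(X_n),$$
and the two bounds differ by at most $C$, by \eqref{eq:cons}. On the other hand $Q_n-Q_n'=-U'(X_n)$. As $X_n$ is independent of $u^0-U'$, a second application of the Efron--Stein inequality gives
\begin{equation}\label{eq:hoeffding}
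\Var(F_n-Q_n)\le2\,\E\|u^0-U'\|_2^2+Cn=o(n\sigma_n^2).
\end{equation}
The statistic $Q_n$ is centered and degenerate, with
$$\Var Q_n=\frac{n-1}{2a^2}\|G^\circ\|_2^2\asymp n\sigma_n^2.$$
So $F_n-\E F_n$ and $Q_n$ have the same limit law and the same asymptotic variance.

\medskip\noindent\emph{Dimension three.} Here $G(x)=L^{-1}\mathcal G(x/L)$, where $\mathcal G\in L^2(\T)$ has Fourier coefficients $(4\pi^2|k|^2)^{-1}$ for $k\ne0$. For a symmetric, degenerate, square integrable kernel with eigenvalues $\lambda_k$, the sum over $i<j$ multiplied by $2/n$ converges in law to $\sum_k\lambda_k(N_k^2-1)$ \cite[Section 5.5.2]{Se}. Therefore
$$\frac{Q_n}{L^2}=\frac1{an}\sum_{i<j}\mathcal G(Z_i-Z_j)\longrightarrow\frac1{8\pi^2a}\sum_{k\ne0}\frac{N_k^2-1}{|k|^2},$$
and the variances converge. Since $F_n/L^2=n^{2/3}W_n$, this is the first case of Theorem~\ref{th:main}.

Moreover $n^{1/6}f_n=L^{-1/2}u(L\cdot)$. By \eqref{eq:pot}, this function differs from $-a^{-1}n^{-1/2}\sum_i\mathcal G(\cdot-Z_i)$ by a term tending to zero in $L^2$. The central limit theorem in the Hilbert space $L^2(\T)$ completes the proof of Theorem~\ref{th:second}.

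\medskip\noindent\emph{Dimension four.} Here $G(x)=(4\pi^2|x|^2)^{-1}+O(L^{-2})$. So
$$\|G^\circ\|_2^2\sim\frac{\log L}{8\pi^2},\qquad\Var Q_n\sim\frac{n\log n}{64\pi^2a^2}.$$
By Hall's theorem \cite[Theorem 1]{Ha}, a $U$-statistic with symmetric degenerate kernel $h$, which may depend on $n$, is asymptotically normal provided
$$\E\big[\E(h(X_1,X_3)h(X_2,X_3)\mid X_1,X_2)^2\big]+n^{-1}\E h^4=o\big((\E h^2)^2\big).$$
For $h(x,y)=G^\circ(x-y)$, the first term is
$$n^{-3}\|G^\circ*G^\circ\|_2^2\le n^{-3}\|G^\circ\|_1^2\|G^\circ\|_2^2\le Cn^{-2}\log L.$$
The second is $O(n^{-2})$, while $(\E h^2)^2\asymp n^{-2}\log^2L$. The condition holds. Since $F_n=n^{5/4}W_n$, the second case of Theorem~\ref{th:main} follows.

\subsection{Higher dimensions}

Let $d\ge5$, let $\cX_n=\{X_1,\dots,X_{n-1}\}$, and let
$$\Delta_n=F(\mu^1)-F(\mu^0)=-\int_0^1u^s(0)\,ds.$$

\begin{lemma}\label{lem:addone}
There is a square integrable, non-constant function $\Delta$ of the Poisson process $\cX$ such that $(\cX_n,\Delta_n)$ converges in distribution to $(\cX,\Delta)$, and $\Delta_n^2$ is uniformly integrable.
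\end{lemma}

\begin{proof}
Let $\eta_k$ be a mollifier at scale $k\le L$. By the Efron--Stein inequality, Young's inequality and \eqref{eq:cons},
$$\E\,(u*\eta_k)(0)^2\le\E\|(u^1-u^0)*\eta_k\|_2^2\le Ck^{d-2d/q_1}.$$
This tends to zero as $k\to\infty$. The same bound holds for $u^0$, because $\|(u-u^0)*\eta_k\|_\infty\le Ck^{-d/q_1}$. Since $|u^s(0)-(u^0*\eta_k)(0)|\le Ck$, the variables $\Delta_n^2$ are uniformly integrable.

By \eqref{eq:cons}, the family $(\cX_n,(u^s)_{s\in[0,1]})$ is tight. Consider a limit. By Lemma~\ref{lem:local} and stationarity, $u^0$ is the potential of the stationary allocation. Its additive constant is fixed by the condition $(u^0*\eta_k)(0)\to0$ in probability. So $u^0$ is a function of $\cX$ which does not depend on the subsequence.

For $s>0$, the proof of Lemma~\ref{lem:local} shows that $u^s$ satisfies \eqref{eq:min} with sites $\cX\cup\{0\}$. The cell of the origin has volume $s$, and the others have volume one. Moreover $u^s-u^0$ is Lipschitz and in $L^{q_1}$, so it vanishes at infinity.

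These properties determine $u^s$. Indeed, the difference $v$ of two such functions vanishes at infinity. For $\Psi(z)=\mathrm{sign}(z)(|z|-\varepsilon)_+$ we thus have
$$\int\big[\Psi(v(Tx))-\Psi(v(T'x))\big]dx=0.$$
The integrand is non-negative by \eqref{eq:mono}. Letting $\varepsilon\to0$ gives $T=T'$ almost everywhere, and so $v=0$. Hence $\Delta=-\int_0^1u^s(0)ds$ is a function of $\cX$, and the convergence follows.

If $\Delta$ were constant, then $u^0(0)$ would be bounded, by \eqref{eq:cons}. By stationarity so would be the whole field $u^0$. This is impossible, since $u^0(x)-u^0(Tx)\ge\mathrm{dist}(x,\cX)$.
\end{proof}

Fix $\varepsilon>0$. Choose a bounded continuous function $\phi$ of the configuration in a bounded ball, with $\E(\Delta-\phi(\cX))^2<\varepsilon$. By Lemma~\ref{lem:addone}, $\E(\Delta_n-\phi(\cX_n))^2<\varepsilon$ for large $n$. Let $\phi_i$ be $\phi$ evaluated on the other $n-1$ points as seen from $X_i$, and let $\E_i$ be the conditional expectation given $X_1,\dots,X_i$.

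The martingale increment $(\E_i-\E_{i-1})F_n$ is unchanged if we subtract from $F_n$ the cost with $X_i$ removed. Therefore
$$\E\Big(F_n-\E F_n-\sum_{i=1}^n(\E_i-\E_{i-1})\phi_i\Big)^2\le n\varepsilon.$$
The martingale $\sum_i(\E_i-\E_{i-1})\phi_i$ has bounded increments. The conditional variance of its $i$-th increment is the variance of $\E_i\phi_i$ with respect to the position of $X_i$. It changes by $O(1/n)$ when one of $X_1,\dots,X_{i-1}$ is moved, so it is concentrated around its mean. When $i/n\to t$, this mean tends to $\Var\E(\phi(\cX)\mid\cX_{(t)})$, where $\cX_{(t)}$ is obtained by keeping each point of $\cX$ independently with probability $t$.

Apply the martingale central limit theorem and let $\varepsilon\to0$. We find that $(F_n-\E F_n)/\sqrt n$ converges to $\tau_dN$, with convergence of the variance, where
$$\tau_d^2=\int_0^1\Var\E(\Delta\mid\cX_{(t)})\,dt.$$
The integrand tends to $\Var\Delta>0$ as $t\to1$, so $\tau_d>0$. The proof of Theorem~\ref{th:main} is complete.\qed

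\section{Variants and open questions}\label{sec:final}

The estimate \eqref{eq:hoeffding} says more than Theorem~\ref{th:main}. For $d=3$ and $d=4$, the centered cost is asymptotically equal in $L^2$ to an explicit pair statistic of the same sample. In particular $(W_n-\E W_n)/\sqrt{\Var W_n}$ has a limit law in which $a_d$ does not appear.

We do not know $a_d$ in closed form, but \eqref{eq:defa} is a variational formula from which it can be bounded. Let $\omega_d$ be the volume of the unit ball. By \eqref{eq:b}, the mass per unit volume of $\frac12\sum_{i,j} b_{ij}$ is $(d-1)\E|T(0)|^{-1}$. Applying Cauchy--Schwarz to $p\cdot\langle D\Pi\psi^p\rangle=|p|^2$, and using isotropy and $|T(0)|\ge\mathrm{dist}(0,\cX)$, we get
$$\frac1{a_d}\le\frac{d-1}d\,\E\frac1{|T(0)|}\le\Gamma\Big(2-\frac1d\Big)\,\omega_d^{1/d}.$$

Our theorems concern one uniform sample on the torus, and two extensions are not proved here. The first is to domains with a boundary and to non-uniform laws. Stationarity was used in Section~\ref{sec:osc}, and again to know that the potential is centered. Without it one would have to show that the mean of the potential is $o(\sigma_n)$.

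The second is to the bipartite matching of two samples of equal size, as in \cite{BB}. We expect the same limit laws in dimensions three and four, with a different constant. However, the dual problem is then piecewise linear, so the network \eqref{eq:deriv} is no longer available, and another way of defining the conductivity is needed.

\begin{thebibliography}{99}
\small
\bibitem{AKT} M. Ajtai, J. Koml\'os and G. Tusn\'ady. On optimal matchings. \emph{Combinatorica} 4 (1984), 259--264.
\bibitem{AST} L. Ambrosio, F. Stra and D. Trevisan. A PDE approach to a 2-dimensional matching problem. \emph{Probab. Theory Related Fields} 173 (2019), 433--477.
\bibitem{AGGT} V. Armegioiu, M. Goldman, F. Grotto and D. Trevisan. Exact asymptotics for the 2D Euclidean random matching problem. arXiv:2609.08717.
\bibitem{AFK} S. Armstrong, S. Ferguson and T. Kuusi. Homogenization, linearization, and large-scale regularity for nonlinear elliptic equations. \emph{Comm. Pure Appl. Math.} 74 (2021).
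\bibitem{AS} S. Armstrong and C. Smart. Quantitative stochastic homogenization of convex integral functionals. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 49 (2016).
\bibitem{BB} F. Barthe and C. Bordenave. Combinatorial optimization over two random point sets. \emph{S\'eminaire de Probabilit\'es XLV}, Springer, 2013.
\bibitem{BHH} J. Beardwood, J. Halton and J. Hammersley. The shortest path through many points. \emph{Proc. Cambridge Philos. Soc.} 55 (1959).
\bibitem{Bi} M. Biskup. Recent progress on the random conductance model. \emph{Probab. Surv.} 8 (2011).
\bibitem{BG} L. Boccardo and T. Gallou\"et. Non-linear elliptic and parabolic equations involving measure data. \emph{J. Funct. Anal.} 87 (1989).
\bibitem{BLM} S. Boucheron, G. Lugosi and P. Massart. \emph{Concentration Inequalities}. Oxford University Press, 2013.
\bibitem{BM} J. Boutet de Monvel and O. Martin. Almost sure convergence of the minimum bipartite matching functional in Euclidean space. \emph{Combinatorica} 22 (2002).
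\bibitem{CLPS} S. Caracciolo, C. Lucibello, G. Parisi and G. Sicuro. Scaling hypothesis for the Euclidean bipartite matching problem. \emph{Phys. Rev. E} 90 (2014), 012118.
\bibitem{DMT} M. D'Achille, F. Mattesini and D. Trevisan. Concentration for random Euclidean combinatorial optimization. arXiv:2602.21851.
\bibitem{GKL} F. de Gournay, J. Kahn and L. Lebrat. Differentiation and regularity of semi-discrete optimal transport with respect to the parameters of the discrete measure. \emph{Numer. Math.} 141 (2019).
\bibitem{BGM} E. del Barrio, E. Gin\'e and C. Matr\'an. Central limit theorems for the Wasserstein distance between the empirical and the true distributions. \emph{Ann. Probab.} 27 (1999).
\bibitem{BL} E. del Barrio and J.-M. Loubes. Central limit theorems for empirical transportation cost in general dimension. \emph{Ann. Probab.} 47 (2019).
\bibitem{DSS} S. Dereich, M. Scheutzow and R. Schottstedt. Constructive quantization: approximation by empirical measures. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 49 (2013).
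\bibitem{DY} V. Dobri\'c and J. Yukich. Asymptotics for transportation cost in high dimensions. \emph{J. Theoret. Probab.} 8 (1995).
\bibitem{Du} R. Dudley. The speed of mean Glivenko--Cantelli convergence. \emph{Ann. Math. Statist.} 40 (1969).
\bibitem{F} S. Feng. Fluctuations of the quadratic matching cost on the flat torus: dimensions five and higher. arXiv:2610.14304.
\bibitem{FM} S. Feng and G. Mordant. Fluctuations of the quadratic matching cost on the flat torus: dimensions two, three and four. arXiv:2609.26597.
\bibitem{Ha} P. Hall. Central limit theorem for integrated square error of multivariate nonparametric density estimators. \emph{J. Multivariate Anal.} 14 (1984).
\bibitem{HS} M. Huesmann and K.-T. Sturm. Optimal transport from Lebesgue to Poisson. \emph{Ann. Probab.} 41 (2013).
\bibitem{HW} M. Huesmann and A. Wachtel. Asymptotic transportation cost of the optimal matching subject to different boundary conditions. arXiv:2611.17066.
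\bibitem{NS} A. Naddaf and T. Spencer. On homogenization and scaling limit of some gradient perturbations of a massless free field. \emph{Comm. Math. Phys.} 183 (1997).
\bibitem{PY} M. Penrose and J. Yukich. Central limit theorems for some graphs in computational geometry. \emph{Ann. Appl. Probab.} 11 (2001).
\bibitem{Se} R. Serfling. \emph{Approximation Theorems of Mathematical Statistics}. Wiley, 1980.
\end{thebibliography}

\end{document}
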